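\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Lyapunov Exponents under Vanishing Additive Noise]{Stability of Lyapunov Exponents under Vanishing Additive Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb an ergodic incompressible $C^{1,\alpha}$ flow on a torus of any dimension by additive white noise and prove that all Lyapunov exponents converge to the unperturbed ones as the noise vanishes. For incompressible $C^2$ flows on $\T^3$ and area-preserving $C^2$ diffeomorphisms of $\T^2$, ergodicity is not needed: the top exponent always converges to the Kolmogorov--Sinai entropy. We assume no hyperbolicity and no nondegeneracy of the action of the noise on tangent vectors.
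\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stochastic stability of Lyapunov exponents of conservative systems. The question is whether the exponents measured in the presence of weak noise, such as molecular diffusion in an incompressible fluid, are close to those of the noiseless dynamics.

Let $b$ be a divergence-free vector field on $\T^d=\R^d/\mathbb{Z}^d$ and let $W$ be a standard $d$-dimensional Wiener process. The equation
\begin{equation}\label{eq:SDE}
dX_t=b(X_t)\,dt+\eps\,dW_t
\end{equation}
generates a random flow preserving the Lebesgue measure $m$. Its derivative solves
\begin{equation}\label{eq:linearization}
\tfrac{d}{dt}B_t=Db(X_t)B_t
\end{equation}
and has nonrandom Lyapunov exponents $\lambda_1^\eps\ge\dots\ge\lambda_d^\eps$ for each $\eps>0$. For $\eps=0$, the exponents $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ depend on the initial point, unless $m$ is ergodic. The stability problem is to decide whether
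\begin{equation}\label{eq:stability}
\lim_{\eps\to0}\lambda_i^\eps=\int_{\T^d}\lambda_i(x)\,m(dx),\qquad i=1,\dots,d.
\end{equation}

Subadditivity gives upper semicontinuity of $\lambda_1^\eps+\dots+\lambda_i^\eps$. There is no equally general reason for lower semicontinuity. Positive exponents can be destroyed by $C^1$-small deterministic perturbations of the dynamics \cite{Boc,Bes}, and exponents of quasi-periodic cocycles can be discontinuous in the $C^\infty$ topology \cite{WY}. Kifer \cite{Kif} showed that they can also collapse under random perturbations. Continuity is known in the presence of invariant cones \cite{Rue} and for products of independent matrices \cite{FK,BV,AEV}, but a general flow has neither structure.

The results closest to ours are due to Young \cite{You} and to Ledrappier and Young \cite{LY91}; see \cite{FGQ} for an extension to non-invertible matrices. In \cite{LY91}, stability is proved for general cocycles, including derivatives of volume-preserving diffeomorphisms, under a regularity condition on the perturbation. Roughly speaking, the noise is required to spread out tangent directions, with bounds polynomial in $\eps$. Additive noise does not appear in \eqref{eq:linearization} and reaches tangent vectors only through the variation of $Db$. For particular models this indirect action can be shown to be nondegenerate, which is one ingredient of the lower bounds in \cite{BXY,BBP}. In general it is degenerate. It is absent in any region where $b$ is affine, and for $b\in C^{1,\alpha}$ the relevant H\"ormander brackets are not defined. To our knowledge, \eqref{eq:stability} has remained open for additive noise without a nondegeneracy assumption, even for smooth ergodic flows.

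We prove \eqref{eq:stability} for \emph{every} ergodic divergence-free $b\in C^{1,\alpha}$ in every dimension (Corollary~\ref{cor:ergodic}). This follows from Theorem~\ref{thm:main}, which applies to all H\"older linear equations over the flow. In low dimensions we remove ergodicity as well. For every divergence-free $C^2$ field on $\T^3$, Theorem~\ref{thm:3d} gives
\[
\lim_{\eps\to0}(\lambda_1^\eps,\lambda_2^\eps,\lambda_3^\eps)=(h,0,-h),
\]
where $h$ is the Kolmogorov--Sinai entropy. Theorem~\ref{thm:maps} is the corresponding statement for every area-preserving $C^2$ diffeomorphism of $\T^2$. Some assumption is necessary in higher dimensions, since \eqref{eq:stability} fails for a smooth non-ergodic flow on $\T^6$.

Our approach is modeled on the analysis of long exit times from a repelling equilibrium by Bakhtin and Chen \cite{BC}. They identify a stay of duration $K\log\eps^{-1}$ near the repeller with the event that a random vector falls in a set of polynomially small size. Their comparison with the linearized system is valid only up to time $\theta\log\eps^{-1}$ with small $\theta$, and they reach arbitrary $K$ by iterating it a bounded number of times. In our problem, the repeller is the slow Oseledets subspace, viewed in projective space. The top exponent can drop only if tangent vectors spend long periods near this subspace. We exclude such periods by the same two steps: an iterated comparison on logarithmic time intervals and a small ball estimate. In the context of Lyapunov exponents, logarithmic blocks and polynomial non-concentration already appear in \cite{You,LY91}.

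The new part is the small ball estimate. The Malliavin calculus bounds of \cite{BC} are not available, because the tangent direction need not have a density. We use instead that the \emph{duration} of a very short piece of a diffusion path cannot be inferred from its endpoints. Changing the duration by $s$ near a point $x$ inserts a factor close to $I+sDb(x)$ in the solution of \eqref{eq:linearization}. The solution is multilinear in several such factors, and a decoupling inequality shows that they move a vector off the repeller unless it contains a subspace invariant under all the matrices $Db$ along the orbit. For ergodic flows such subspaces can be factored out. On $\T^3$ they are excluded by Pesin theory.

Section~\ref{sec:setting} contains the assumptions and the theorems. In Section~\ref{sec:proof}, we reduce the theorems to an escape estimate and two geometric lemmas. The iteration is carried out in Section~\ref{sec:approx}, the escape estimate is proved in Section~\ref{sec:small-ball}, and the geometric lemmas are proved in Section~\ref{sec:geometry}.

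\section{Setting and main results}\label{sec:setting}

We begin with a general linear equation driven by \eqref{eq:SDE}. The standing assumptions are:
\begin{itemize}
\item $b:\T^d\to\R^d$ is Lipschitz and divergence-free, with flow $(S^t)$;
\item $a$ is a map from $\T^d$ to real $N\times N$ matrices, H\"older continuous with exponent $\alpha\in(0,1]$, and $A=\sup_x\|a(x)\|$;
\item $X$ solves \eqref{eq:SDE}, where $X_0$ has law $m$ and is independent of $W$.
\end{itemize}
The process $X$ is stationary. We define the perturbed and unperturbed propagators by
\[
\partial_tB^\eps_{s,t}=a(X_t)B^\eps_{s,t},\quad B^\eps_{s,s}=I,\qquad
\partial_tB_t(x)=a(S^tx)B_t(x),\quad B_0(x)=I.
\]
The top exponent of the perturbed equation is
\begin{equation}\label{eq:Lambda}
\Lambda(\eps)=\lim_{t\to\infty}\frac1t\EE\log\|B^\eps_{0,t}\|=\inf_{t>0}\frac1t\EE\log\|B^\eps_{0,t}\|.
\end{equation}
Since $X$ is ergodic for $\eps>0$, this is also the almost sure growth rate.

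By the Oseledets theorem (see \cite{Arn}), the following objects are defined and measurable on an invariant set of full measure:
\begin{itemize}
\item the top exponent $\chi(x)=\lim_{t\to\infty}t^{-1}\log\|B_t(x)\|$, which is constant on orbits;
\item an invariant splitting $\R^N=E(x)\oplus F(x)$ with $E(x)\neq\{0\}$, such that $t^{-1}\log|B_t(x)v|\to\chi(x)$ uniformly over unit vectors $v\in E(x)$, and
\[
\limsup_{t\to\infty}\frac1t\log\big\|B_t(x)|_{F(x)}\big\|<\chi(x);
\]
\item the projection $P(x)$ onto $E(x)$ along $F(x)$, which satisfies
\begin{equation}\label{eq:equivariance}
P(S^tx)B_t(x)=B_t(x)P(x).
\end{equation}
\end{itemize}
We call $F(x)$ the slow subspace. It may be trivial. The next condition is an orbitwise version of the quasi-irreducibility condition for independent matrices, cf.~\cite{FK}.
\begin{itemize}
\item[(I)] For almost every $x$, no nonzero subspace of $F(x)$ is invariant under all the matrices $a(S^tx)$, $t\ge0$.
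\end{itemize}

\begin{Th}\label{thm:main}
Suppose that $m$ is ergodic for $(S^t)$, or that \textup{(I)} holds. Then
\begin{equation}\label{eq:main}
\lim_{\eps\to0}\Lambda(\eps)=\int\chi\,dm.
\end{equation}
\end{Th}

\begin{Cor}\label{cor:ergodic}
Let $b\in C^{1,\alpha}(\T^d;\R^d)$ be divergence-free, with $\alpha>0$. Suppose that $m$ is ergodic for its flow, with Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Then $\lambda_i^\eps\to\lambda_i$ as $\eps\to0$, for every $i$.
\end{Cor}

In dimension three no assumption on the dynamics is needed. We write $h_m$ for the Kolmogorov--Sinai entropy with respect to $m$.

\begin{Th}\label{thm:3d}
For every divergence-free $b\in C^2(\T^3;\R^3)$, relation \eqref{eq:stability} holds:
\[
\lim_{\eps\to0}(\lambda_1^\eps,\lambda_2^\eps,\lambda_3^\eps)=\big(h_m(S^1),\,0,\,-h_m(S^1)\big).
\]
\end{Th}

Our last result is in discrete time. Its setting is as follows:
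\begin{itemize}
\item $f$ is a $C^2$ diffeomorphism of $\T^2$ preserving $m$, and $\|(Df)^{\pm1}\|\le e^A$;
\item $\xi_1,\xi_2,\dots$ are i.i.d.\ vectors in $\R^2$ with a density and a finite first moment;
\item $X_{n+1}=f(X_n)+\eps\xi_{n+1}$, where $X_0$ has law $m$ and is independent of $(\xi_n)$;
\item $S^n=f^n$, $B_n(x)=Df^n(x)$, and $B^\eps_{k,n}=Df(X_{n-1})\cdots Df(X_k)$.
\end{itemize}
We define $\Lambda(\eps)$, $\chi$, $E$, $F$ and $P$ as above, with integer times.

\begin{Th}\label{thm:maps}
For every such $f$ and every such noise, $\lim_{\eps\to0}\Lambda(\eps)=h_m(f)$.
\end{Th}

\begin{Rem}
\begin{enumerate}
\item Every torus of dimension at least three carries smooth ergodic incompressible flows with nonzero exponents \cite{HPT}. An exponentially mixing flow on $\T^3$ is constructed in \cite{JZ}.
\item Theorems~\ref{thm:3d} and~\ref{thm:maps} allow chaotic and regular regions to coexist. They show that an ABC flow or a Chirikov standard map has positive entropy if and only if its noisy top exponent stays bounded away from zero as $\eps\to0$. They do not decide whether this happens.
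\item If $b$ is a constant vector with rationally independent components, Theorem~\ref{thm:main} applies to the Schr\"odinger equation $-\psi''+U(x+tb+\eps W_t)\psi=z\psi$. It gives stability of the exponent for every H\"older potential $U$ and every real energy $z$, with no Diophantine condition.
\item Ergodicity cannot simply be omitted from Corollary~\ref{cor:ergodic}. Take a smooth divergence-free field $b$ on $\T^3$ whose top exponent $\chi$ is not almost everywhere constant. One such field is the suspension of a Hamiltonian isotopy of $\T^2$ ending at Katok's map of a disc \cite{Kat}, extended by the identity. For the field $(b(x),b(y))$ on $\T^6$, the noisy top exponent equals that of either factor, so it converges to $\int\chi\,dm$. The right-hand side of \eqref{eq:stability} is $\iint\max\{\chi(x),\chi(y)\}\,dx\,dy$, which is strictly larger.
\item We obtain no rate of convergence, and we do not treat dissipative systems or state-dependent noise.
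\end{enumerate}
\end{Rem}

\section{Proof of main results}\label{sec:proof}

The following definitions apply in both continuous and discrete time. For $K>0$, set
\begin{equation}\label{eq:T}
T=T(\eps,K)=\lceil K\log\eps^{-1}\rceil.
\end{equation}
A random unit vector $v$ is \emph{admissible} if the pair $(X_0,v)$ is independent of the driving noise. Thus $v$ may depend on $X_0$ in any way, and in particular it may lie in $F(X_0)$. We say that the \emph{escape estimate} holds if for every $\delta>0$ there is $M>0$ such that, for every $K>0$,
\begin{equation}\label{eq:escape}
\limsup_{\eps\to0}\ \sup_{v\text{ admissible}}\Pp\Big\{|B^\eps_{0,T}v|<\eps^Me^{(\chi(X_0)-\delta)T}\Big\}\le\delta.
\end{equation}
The factor $\eps^M$ accounts for the growth lost while the vector is near the slow subspace. It is essential that $M$ does not depend on $K$.

\begin{Lemma}\label{lem:reduction}
One always has $\limsup_{\eps\to0}\Lambda(\eps)\le\int\chi\,dm$. The escape estimate implies \eqref{eq:main}.
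\end{Lemma}

\begin{proof}
For fixed $t$, bounded convergence gives $\EE\log\|B^\eps_{0,t}\|\to\int\log\|B_t\|\,dm$ as $\eps\to0$. The first claim follows from \eqref{eq:Lambda} on dividing by $t$ and letting $t\to\infty$.

Assume \eqref{eq:escape}. For small $\eps$, the event in \eqref{eq:escape} has probability at most $2\delta$ for all admissible $v$. On that event we still have $\log|B^\eps_{0,T}v|\ge-AT\ge(\chi(X_0)-2A)T$. Hence
\begin{equation}\label{eq:mean-growth}
\frac1T\,\EE\log|B^\eps_{0,T}v|\ge\int\chi\,dm-\delta-\frac MK-4A\delta.
\end{equation}
Fix a unit vector $v_0$ and put $v_j=B^\eps_{0,jT}v_0/|B^\eps_{0,jT}v_0|$. Then
\[
\log\|B^\eps_{0,nT}\|\ge\sum_{j=0}^{n-1}\log|B^\eps_{jT,(j+1)T}v_j|.
\]
The point $X_{jT}$ has law $m$, and $(X_{jT},v_j)$ is independent of the noise after time $jT$. So \eqref{eq:mean-growth} applies to every term, and its right-hand side is a lower bound for $\Lambda(\eps)$. Let $\eps\to0$, then $K\to\infty$, and then $\delta\to0$.
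\end{proof}

The two propositions below are proved in Section~\ref{sec:small-ball}.

\begin{Prop}\label{prop:flows}
In continuous time, \textup{(I)} implies the escape estimate.
\end{Prop}

In the setting of Theorem~\ref{thm:maps}, the exponents are $\pm\chi(x)$. If $\chi(x)>0$, then $F(x)$ is a line. We choose a unit vector $e(x)\in F(x)$ measurably and define
\begin{equation}\label{eq:ell}
\ell_x(\zeta)=P(f(x))\,D^2f(x)(\zeta,e(x)),\quad\zeta\in\R^2,\qquad H=\{x:\chi(x)>0,\ \ell_x\ne0\}.
\end{equation}
The counterpart of (I) is the following condition.
\begin{itemize}
\item[(I$'$)] For almost every $x$ with $\chi(x)>0$, there is $n\ge1$ such that $f^n(x)\in H$.
\end{itemize}

\begin{Prop}\label{prop:maps}
In the setting of Theorem~\ref{thm:maps}, \textup{(I$'$)} implies the escape estimate.
\end{Prop}

We also need two deterministic facts, proved in Section~\ref{sec:geometry}.

\begin{Lemma}\label{lem:3d}
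Let $b\in C^2(\T^3;\R^3)$ be divergence-free and let $a=Db$. Then the exponents at almost every $x$ are $\chi(x),0,-\chi(x)$, and \textup{(I)} holds.
\end{Lemma}

\begin{Lemma}\label{lem:2d}
If \textup{(I$'$)} fails, then there is a basis of $\R^2$ in which all the matrices $Df(x)$, $x\in\T^2$, are upper triangular with the same diagonal.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under (I), apply Proposition~\ref{prop:flows} and Lemma~\ref{lem:reduction}. Suppose now that $m$ is ergodic, so that $\chi$ is constant. It remains to prove $\liminf\Lambda(\eps)\ge\chi$, and we use induction on $N$.

Suppose first that the matrices $a(y)$, $y\in\T^d$, have no common invariant subspace other than $\{0\}$ and $\R^N$. This includes the case $N=1$. Almost every forward orbit is dense, $a$ is continuous, and $F(x)\neq\R^N$. Therefore (I) holds.

Otherwise, let $V$ be a proper nonzero invariant subspace. Then $a$ induces H\"older linear equations on $V$ and on $\R^N/V$. Their perturbed top exponents are at most $\Lambda(\eps)$. By the induction hypothesis, it suffices to show that one of them has unperturbed top exponent $\chi$. If the equation on $V$ does not, then $V\subset F(x)$ almost everywhere. For $0\ne v\in E(x)$, \eqref{eq:equivariance} then gives
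\[
|B_n(x)v|=|P(S^nx)B_n(x)v|\le\|P(S^nx)\|\dist(B_n(x)v,V).
\]
By Poincar\'e recurrence, $\|P(S^nx)\|$ is bounded along a subsequence. So the quotient equation has top exponent $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
The $i$th exterior power of the solution of \eqref{eq:linearization} solves a linear equation whose coefficient $a(x)$ is a linear function of $Db(x)$. Theorem~\ref{thm:main} gives $\lambda_1^\eps+\dots+\lambda_i^\eps\to\lambda_1+\dots+\lambda_i$ for each $i$.
\end{proof}

In the next two proofs we use Pesin's formula \cite{Pes}: the entropy of a volume-preserving $C^2$ diffeomorphism is the integral of the sum of its positive exponents. In both cases this integral is $\int\chi\,dm$.

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
Lemma~\ref{lem:3d} and Theorem~\ref{thm:main} give $\lambda_1^\eps\to h_m(S^1)$. The adjoint in $L^2(m)$ of $\frac{\eps^2}2\Delta+b\cdot\nabla$ is $\frac{\eps^2}2\Delta-b\cdot\nabla$. Hence $(X_{t-s})_{0\le s\le t}$ is a stationary diffusion with drift $-b$. The propagator of $-Db$ along this reversed path is $(B^\eps_{0,t})^{-1}$. It follows that $-\lambda_3^\eps$ is the perturbed top exponent of the field $-b$, so it converges to $h_m(S^{-1})=h_m(S^1)$. Finally, $\lambda_1^\eps+\lambda_2^\eps+\lambda_3^\eps=0$.
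\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Under (I$'$), apply Proposition~\ref{prop:maps} and Lemma~\ref{lem:reduction}. Otherwise, let $c\ge1$ and $c^{-1}$ be the moduli of the diagonal entries in Lemma~\ref{lem:2d}. Any product of $n$ values of $Df$ has norm between $c^n$ and $Cnc^n$. Thus $\Lambda(\eps)=\log c=\chi(x)$ for all $\eps$ and $x$.
\end{proof}

\section{Approximations}\label{sec:approx}

The results of this section hold in continuous and in discrete time, and they use neither (I) nor (I$'$). From now on, $C$ denotes constants independent of $\eps$, and limits are taken as $\eps\to0$.

The functions $\chi$ and $P$ are only measurable. We compare their values at nearby points by means of the following observation.

\begin{Lemma}\label{lem:lusin}
Let $\varphi$ be a measurable map from $\T^d$ to a Euclidean space. If random points $y_\eps$ and $y'_\eps$ both have law $m$ and $\dist(y_\eps,y_\eps')\to0$ in probability, then $\varphi(y_\eps)-\varphi(y'_\eps)\to0$ in probability.
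\end{Lemma}

\begin{proof}
By Lusin's theorem, for each $\delta>0$ the map $\varphi$ is uniformly continuous on a compact set of measure at least $1-\delta$. Both points belong to this set with probability at least $1-2\delta$.
\end{proof}

We first treat a single time interval, short enough for $X$ to follow one deterministic orbit.

\begin{Lemma}\label{lem:one-step}
There is $\theta>0$ with the following property. Let $\tau=\tau(\eps)$ be integers with $\tau\to\infty$ and $\tau\le\theta\log\eps^{-1}$. Then $\chi(X_\tau)-\chi(X_0)\to0$ in probability. Moreover, for all $r,\delta>0$, with probability tending to $1$, every $w$ with $|P(X_0)w|\ge r|w|$ satisfies
\[
|B^\eps_{0,\tau}w|\ge e^{(\chi(X_0)-\delta)\tau}|w|,\qquad |P(X_\tau)B^\eps_{0,\tau}w|\ge\tfrac12|B^\eps_{0,\tau}w|.
\]
\end{Lemma}

\begin{proof}
In continuous time, let $L_0$ be the Lipschitz constant of $b$ and let $\Xi=\sup_{t\le\tau}|W_t|$. In discrete time, let $L_0=A$, $\alpha=1$ and $\Xi=\sum_{j\le\tau}|\xi_j|$. Choose $\theta$ so that $L_0\theta\le1/4$ and $2A\theta\le\alpha/4$.

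With probability tending to $1$, we have $\Xi\le\eps^{-1/4}$. On this event, Gronwall's inequality gives
\[
\sup_{t\le\tau}\dist(X_t,S^tX_0)\le\eps e^{L_0\tau}\Xi\le\eps^{1/2}.
\]
Duhamel's formula, or a telescoping sum in discrete time, then yields
\begin{equation}\label{eq:shadow}
\|B^\eps_{0,\tau}-B_\tau(X_0)\|\le C\tau e^{A\tau}\eps^{\alpha/2}=o(e^{-A\tau}).
\end{equation}
Both $X_\tau$ and $S^\tau X_0$ have law $m$. By Lemma~\ref{lem:lusin},
\begin{equation}\label{eq:P-close}
\chi(X_\tau)-\chi(X_0)\to0,\qquad P(X_\tau)-P(S^\tau X_0)\to0
\end{equation}
in probability.

Let $|w|=1$ and $|P(X_0)w|\ge r$. Put $w'=B^\eps_{0,\tau}w$ and $w''=B_\tau(X_0)w$. Below, $o(1)$ stands for quantities tending to zero in probability, uniformly over such $w$. The defining properties of $E$ and $F$ give
\[
|B_\tau(X_0)P(X_0)w|\ge re^{(\chi(X_0)-o(1))\tau},\qquad
\frac{|B_\tau(X_0)(I-P(X_0))w|}{|B_\tau(X_0)P(X_0)w|}=o(1).
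\]
By \eqref{eq:equivariance}, it follows that
\[
|w''|\ge e^{(\chi(X_0)-o(1))\tau},\qquad|w''-P(S^\tau X_0)w''|=o(1)|w''|.
\]
Since $|w''|\ge e^{-A\tau}$, \eqref{eq:shadow} gives $|w'-w''|=o(1)|w''|$. This proves the first inequality. The law of $\|P(X_\tau)\|$ does not depend on $\eps$, so \eqref{eq:P-close} gives $|w'-P(X_\tau)w'|=o(1)|w'|$. This proves the second.
\end{proof}

Iterating, we reach any multiple of $\log\eps^{-1}$.

\begin{Lemma}\label{lem:iteration}
Let $K,r,\delta>0$ and let $T$ be given by \eqref{eq:T}. With probability tending to~$1$,
\begin{equation}\label{eq:iteration}
|P(X_0)w|\le e^{-(\chi(X_0)-\delta)T}|B^\eps_{0,T}w|+r|w|\qquad\text{for all }w.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $r\le1/2$. Fix an integer $n>K/\theta$, and divide $[0,T]$ into $n$ intervals of length $\lfloor T/n\rfloor$ or $\lceil T/n\rceil$. By stationarity, Lemma~\ref{lem:one-step} applies to each interval, with $\delta/4$ in place of $\delta$. Since $n$ is fixed, with probability tending to $1$ its conclusions hold on all the intervals, and $\chi(X_t)\ge\chi(X_0)-\delta/4$ at all division points $t$.

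The second inequality of that lemma on one interval supplies its hypothesis on the next. Hence $|P(X_0)w|\ge r|w|$ implies
\[
|B^\eps_{0,T}w|\ge e^{(\chi(X_0)-\delta/2)T}|w|.
\]
Also, $\|P(X_0)\|\le e^{\delta T/2}$ with probability tending to $1$. This gives \eqref{eq:iteration} for such $w$. For all other $w$ it is trivial.
\end{proof}

\section{Small ball estimates}\label{sec:small-ball}

Inequality \eqref{eq:iteration} says nothing about a single vector very close to the slow subspace. We will apply it to normalized differences of several such vectors, obtained by resampling parts of the trajectory while keeping its future fixed.

Throughout this section, $v=v_\eps$ is an arbitrary family of admissible vectors. A bound on the upper limit of a probability that holds for every such family also holds for the supremum in \eqref{eq:escape}. Proposition~\ref{prop:flows} is proved in Sections~\ref{sec:times}--\ref{sec:decoupling}.

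\subsection{Choice of resampling times}\label{sec:times}
Let $Q=\{t_1<\dots<t_k\}$ be a nonempty finite set of positive times, and let $t_0=0$. Put $G_i(x)=B_{t_i-t_{i-1}}(S^{t_{i-1}}x)$. For $J\subset\{1,\dots,k\}$, define
\[
D_J(x)=a^J_k(x)G_k(x)\cdots a^J_1(x)G_1(x),\qquad
a_i^J(x)=\begin{cases}a(S^{t_i}x),&i\in J,\\ I,&i\notin J,\end{cases}
\]
and
\begin{equation}\label{eq:gamma}
\gamma_Q(x)=\min_{|u|=1}\ \max_J\ |P(S^{t_k}x)D_J(x)u|.
\end{equation}

\begin{Lemma}\label{lem:times}
Under \textup{(I)}, for every $\delta>0$ there is $Q$ such that $m\{\gamma_Q=0\}\le\delta$.
\end{Lemma}

\begin{proof}
Fix $x$ such that the property in (I) holds at $S^nx$ for all integers $n\ge0$. Write $a_s=a(S^sx)$, $B_s=B_s(x)$ and $\tilde a_s=B_s^{-1}a_sB_s$. Then $B_{t_k}^{-1}D_J(x)$ is the time-ordered product of the matrices $\tilde a_{t_i}$, $i\in J$. By \eqref{eq:equivariance}, $\gamma_Q(x)>0$ if and only if the subspace
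\[
V_Q=\{u:\ \tilde a_{s_j}\cdots\tilde a_{s_1}u\in F(x)\text{ for all }j\ge0\text{ and }s_1<\dots<s_j\text{ in }Q\}
\]
is trivial. Let $Q$ run through an increasing sequence of finite sets exhausting the positive rationals. The subspaces $V_Q$ decrease, so they stabilize. It suffices to show that their intersection is trivial, since then the sets $\{\gamma_Q>0\}$ increase to a set of full measure.

Suppose that $u\neq0$ belongs to the intersection. By continuity,
\begin{equation}\label{eq:words}
\tilde a_{s_j}\cdots\tilde a_{s_1}u\in F(x)\qquad\text{for all }j\ge0\text{ and }0<s_1<\dots<s_j.
\end{equation}
Fix $t>0$ and a continuous function $c:[0,t]\to\R$. Let $w$ solve $\dot w_s=c(s)a_sw_s$ with $w_0=u$. Then $y_s=B_s^{-1}w_s$ solves $\dot y_s=(c(s)-1)\tilde a_sy_s$. By \eqref{eq:words}, every term of the Picard series for $y_t$ belongs to $F(x)$. Therefore $w_t\in F(S^tx)$.

Let $0<s_1<\dots<s_j<t$. Take for $c$ a sum of bumps of integrals $z_1,\dots,z_j$, each of constant sign, and shrink their supports to the points $s_1,\dots,s_j$. In the limit,
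\[
e^{z_ja_{s_j}}\cdots e^{z_1a_{s_1}}u\in F(S^tx).
\]
Differentiating once in each $z_i$ at zero, we see that $F(S^tx)$ contains
\[
U_t=\operatorname{span}\{a_{s_j}\cdots a_{s_1}u:\ j\ge0,\ 0<s_1<\dots<s_j<t\}.
\]
The subspaces $U_t$ increase, so there is an integer $n$ such that $U_t=U_n$ for all $t\ge n$. For $s\ge n$ we have $a_sU_n\subset U_{s+1}=U_n$. Since $u\in U_n\subset F(S^nx)$, this contradicts (I) at the point $S^nx$.
\end{proof}

For the rest of the proof of Proposition~\ref{prop:flows}, fix $\delta$ and a set $Q$ given by Lemma~\ref{lem:times}, and write $\gamma=\gamma_Q$. We will prove \eqref{eq:escape} with $M=3k+2$. Fix any $K>0$.

\subsection{Pauses of random duration}
Set $\rho=\eps^3$. Let $\sigma_1,\dots,\sigma_k$ be independent and uniform on $[1,2]$, and independent of $(X_0,v,W)$. Consider consecutive time intervals of lengths
\[
t_1-t_0,\quad\rho\sigma_1,\quad t_2-t_1,\quad\rho\sigma_2,\quad\dots,\quad t_k-t_{k-1},\quad\rho\sigma_k,\quad T.
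\]
We call the intervals of length $\rho\sigma_i$ \emph{pauses}, and the other $k+1$ intervals \emph{long}. The total length $T'$ satisfies $0\le T'-T\le t_k+2k$.

Let $\hat X$ start at $X_0$ and solve \eqref{eq:SDE} with the drift switched off during the pauses. Conditionally on $(X_0,v,\sigma_1,\dots,\sigma_k)$, Girsanov's theorem bounds the relative entropy of the law of $\hat X$ with respect to that of $X$ by
\[
\frac{2k\rho\,\|b\|_\infty^2}{2\eps^2}=k\|b\|_\infty^2\,\eps.
\]
By Pinsker's inequality, the total variation distance between these laws is $O(\eps^{1/2})$. Let $\hat B$ be the propagator along $\hat X$ over $[0,T']$. Since $|B^\eps_{0,T'}v|\le C|B^\eps_{0,T}v|$ and $m\{\gamma=0\}\le\delta$, it suffices to prove that $\Pp(\cE_0)\to0$, where
\begin{equation}\label{eq:E0}
\cE_0=\Big\{\gamma(X_0)>0,\ \ e^{-(\chi(X_0)-\delta)T}|\hat Bv|\le\eps^{3k+1}\Big\}.
\end{equation}

We realize $\hat X$ using the following independent inputs:
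\begin{itemize}
\item the pair $(X_0,v)$;
\item one Wiener process for each long interval, with time counted from the beginning of that interval;
\item pairs $\omega_i=(\sigma_i,\beta_i)$, $1\le i\le k$, where $\beta_i$ is a Wiener process on $[0,2]$ independent of $\sigma_i$.
\end{itemize}
If the $i$th pause begins at the point $p_i$, then the path during that pause is
\begin{equation}\label{eq:pause}
s\mapsto p_i+\eps\sqrt\rho\,\beta_i(s/\rho),\qquad0\le s\le\rho\sigma_i.
\end{equation}
It ends at $p_i+\eps\sqrt\rho\,\eta_i$, where $\eta_i=\beta_i(\sigma_i)$.

Let $Y_i$ be the propagator over the $i$th pause, and let $\hat G_1,\dots,\hat G_k$ be the propagators over the first $k$ long intervals. Let $R$ be the propagator over the last long interval, multiplied by $e^{-(\chi(X_0)-\delta)T}$. The vector in \eqref{eq:E0} is then
\[
\Psi(Y_1,\dots,Y_k)=R\,Y_k\hat G_k\cdots Y_1\hat G_1v.
\]
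The points $p_i$ and the matrices $\hat G_i$ and $R$ depend on $\omega_1,\dots,\omega_k$ only through $\eta_1,\dots,\eta_k$. Hence the same is true of the multilinear map $\Psi$.

The times $t_i$ are fixed, so in probability
\begin{equation}\label{eq:finite-time}
\dist(p_i,S^{t_i}X_0)\to0,\qquad\hat G_i-G_i(X_0)\to0,\qquad Y_i\to I.
\end{equation}
Let $q$ be the position at the beginning of the last long interval. Both \eqref{eq:SDE} and Brownian motion preserve $m$, so $q$ has law $m$. Also, $\dist(q,S^{t_k}X_0)\to0$ in probability. By Lemma~\ref{lem:lusin}, $\chi(q)-\chi(X_0)$ and $P(q)-P(S^{t_k}X_0)$ tend to zero in probability. We apply Lemma~\ref{lem:iteration} on the last interval, with $\delta/2$ and $r/2$. It shows that for each $r>0$, with probability tending to $1$,
\begin{equation}\label{eq:R}
|P(S^{t_k}X_0)w|\le|Rw|+r|w|\qquad\text{for all }w\in\R^N.
\end{equation}

\subsection{Decoupling}\label{sec:decoupling}
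For each $i$, let $\omega_i'=(\sigma_i',\beta_i')$ be a conditionally independent copy of $\omega_i$ given $\eta_i$. We take the pairs $(\omega_i,\omega_i')$ independent of each other and of the remaining inputs. Their laws do not depend on $\eps$. Since $(\sigma_i,\eta_i)$ has a joint density, the conditional law of $\sigma_i$ given $\eta_i$ has no atoms. Therefore
\begin{equation}\label{eq:distinct}
\sigma_i\ne\sigma_i'\quad\text{almost surely}.
\end{equation}

Let $Y_i'$ be the propagator along \eqref{eq:pause} with $\omega_i'$ in place of $\omega_i$. The H\"older continuity of $a$ gives
\[
\|Y_i-I-\rho\sigma_ia(p_i)\|\le C\rho^2+C\rho\Big(\eps\sqrt\rho\,\sup_{s\le2}|\beta_i(s)|\Big)^\alpha,
\]
and likewise for $Y_i'$. Together with \eqref{eq:finite-time} and \eqref{eq:distinct}, this shows that
\begin{equation}\label{eq:Z}
Z_i=\frac{Y_i-Y_i'}{\rho(\sigma_i-\sigma_i')}\qquad\text{satisfies}\qquad Z_i-a(S^{t_i}X_0)\to0\ \text{ in probability}.
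\end{equation}

We next use a repeated Cauchy--Schwarz argument, familiar from polynomial anti-concentration estimates such as those of \cite{CTV}. For $0\le j\le k$, let $\cE_j$ be the event that $\gamma(X_0)>0$ and
\[
|\Psi(\tilde Y_1,\dots,\tilde Y_j,Y_{j+1},\dots,Y_k)|\le\eps^{3k+1}
\]
for all $2^j$ choices of $\tilde Y_i\in\{Y_i,Y_i'\}$. For $j=0$, this is \eqref{eq:E0}. For $j<k$, condition on $\eta_{j+1}$ and on all inputs other than $\omega_{j+1}$ and $\omega_{j+1}'$. Then $\cE_{j+1}$ is the intersection of two conditionally independent events, each having the conditional probability of $\cE_j$. By Jensen's inequality, $\Pp(\cE_{j+1})\ge\Pp(\cE_j)^2$. Thus
\begin{equation}\label{eq:box}
\Pp(\cE_0)^{2^k}\le\Pp(\cE_k).
\end{equation}

For $J\subset\{1,\dots,k\}$, let $w_J$ be obtained from $Y_k\hat G_k\cdots Y_1\hat G_1v$ by replacing $Y_i$ with $Z_i$ for all $i\in J$. By \eqref{eq:finite-time} and \eqref{eq:Z},
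\[
w_J-D_J(X_0)v\to0\quad\text{in probability}.
\]
On $\cE_k$, multilinearity of $\Psi$ and the choice $\rho=\eps^3$ give
\[
|Rw_J|\le2^k\eps^{3k+1}\prod_{i\in J}\frac1{\rho|\sigma_i-\sigma_i'|}\le2^k\eps\prod_{i=1}^k\frac1{|\sigma_i-\sigma_i'|}.
\]
The right-hand side tends to zero in probability by \eqref{eq:distinct}.

Now apply \eqref{eq:R} to each $w_J$. The matrices $D_J$ are bounded. So on $\cE_k$, outside an event of vanishing probability,
\[
0<\gamma(X_0)\le\max_J|P(S^{t_k}X_0)D_J(X_0)v|\le Cr,
\]
where $C$ does not depend on $r$. Hence $\limsup\Pp(\cE_k)\le m\{0<\gamma\le Cr\}$. Letting $r\to0$, we get $\Pp(\cE_k)\to0$. By \eqref{eq:box}, $\Pp(\cE_0)\to0$, which proves Proposition~\ref{prop:flows}.\qed

\subsection{Proof of Proposition~\ref{prop:maps}}
In discrete time we resample one position instead of several durations. We prove \eqref{eq:escape} with $M=3$.

On $\{\chi(X_0)=0\}$ we have $P(X_0)=I$, and Lemma~\ref{lem:iteration} with $r=1/2$ gives the required bound with probability tending to $1$. In view of (I$'$), it suffices to show that for each fixed $n\ge1$,
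\begin{equation}\label{eq:map-goal}
\Pp\Big\{f^n(X_0)\in H,\ |B^\eps_{0,T}v|<\eps^3e^{(\chi(X_0)-\delta)T}\Big\}\to0.
\end{equation}
Put
\[
y=f(X_{n-1}),\qquad u=\frac{B^\eps_{0,n}v}{|B^\eps_{0,n}v|},\qquad R=e^{-(\chi(X_0)-\delta)T}B^\eps_{n+1,n+1+T}.
\]
The point $y$ has law $m$, and neither $y$ nor $u$ depends on $(\xi_n,\xi_{n+1})$. Using a lift of $f$ to $\R^2$, we have
\[
X_n=y+\eps\xi_n,\qquad X_{n+1}=f(y)+\eps\eta,\qquad\eta=\xi_{n+1}+\frac{f(y+\eps\xi_n)-f(y)}\eps.
\]
The matrix $R$ depends on $(\xi_n,\xi_{n+1})$ only through $\eta$. For fixed $y$, the map $(\xi_n,\xi_{n+1})\mapsto(\xi_n,\eta)$ preserves Lebesgue measure on $\R^4$.

Lemma~\ref{lem:lusin}, applied to the indicator of $H$, lets us replace $f^n(X_0)$ by $y$ in \eqref{eq:map-goal}. For small $\eps$, the inequality in \eqref{eq:map-goal} implies that $\zeta=\xi_n$ satisfies
\begin{equation}\label{eq:bad}
|R\,Df(y+\eps\zeta)u|\le\eps^2.
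\end{equation}
As in \eqref{eq:R}, Lemmas~\ref{lem:lusin} and~\ref{lem:iteration} show that for each $r>0$, with probability tending to~$1$,
\begin{equation}\label{eq:R-map}
|P(f(y))w|\le|Rw|+r|w|\qquad\text{for all }w\in\R^2.
\end{equation}

Fix $L>1$ and condition on $X_0$, $v$ and all $\xi_j$ with $j\ne n,n+1$. Suppose that
\begin{equation}\label{eq:L}
y\in H,\qquad\|\ell_y\|\ge1/L,\qquad\|P(f(y))\|\le L.
\end{equation}
Fix also a value of $\eta$ for which \eqref{eq:R-map} holds. Let $\zeta$ and $\zeta'$ be two solutions of \eqref{eq:bad} of norm at most $L$. In the following bounds, $\eps$ is small depending only on $f$, $L$ and $r$, and $C_L$ does not depend on $r$.

Apply \eqref{eq:R-map} to $Df(y+\eps\zeta)u$. This gives $|P(f(y))Df(y)u|\le C_Lr$, so $|P(y)u|\le C_Lr$ by \eqref{eq:equivariance}. Hence $u$ is within $C_Lr$ of $\pm e(y)$. Next apply \eqref{eq:R-map} to
\[
w=\eps^{-1}\big(Df(y+\eps\zeta)-Df(y+\eps\zeta')\big)u=D^2f(y)(\zeta-\zeta',u)+o(1),
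\]
where the error is uniform because $f\in C^2$. Since $|Rw|\le2\eps$, we obtain
\[
|\ell_y(\zeta-\zeta')|\le C_Lr.
\]
Thus the solutions of \eqref{eq:bad} of norm at most $L$ lie in a strip of width $C_Lr$.

If $|\xi_n|,|\xi_{n+1}|\le L$, then $|\eta|\le CL$. By Fubini's theorem, these bounds together with \eqref{eq:bad} and \eqref{eq:R-map} confine $(\xi_n,\xi_{n+1})$ to a set of Lebesgue measure at most $C_Lr$. This pair has a fixed density, so the conditional probability of such a set tends to zero with $r$, uniformly in the conditioning and in $\eps$.

We have excluded the event that $|\xi_n|$ or $|\xi_{n+1}|$ exceeds $L$, and the event that $y\in H$ but \eqref{eq:L} fails. Their probabilities do not depend on $\eps$ and vanish as $L\to\infty$. Letting $\eps\to0$, then $r\to0$, and then $L\to\infty$ proves \eqref{eq:map-goal}.\qed

\section{Proofs of geometric lemmas}\label{sec:geometry}

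We first identify the exponents for a divergence-free $b\in C^2(\T^3;\R^3)$. Since $Db=0$ almost everywhere on $\{b=0\}$, all exponents vanish at almost every point of this set. At almost every other point, $B_t(x)b(x)=b(S^tx)$ is bounded and, by recurrence, does not tend to zero as $t\to\pm\infty$. So $b(x)$ has exponent zero. The exponents sum to zero, and hence they are $\chi(x),0,-\chi(x)$.

We use the following results of Pesin theory; see \cite{Pes,BP} and, for (P3), also \cite[Section~6]{LY85}. They hold for volume-preserving $C^2$ flows in dimension three and for area-preserving $C^2$ surface diffeomorphisms. Where $\chi(x)>0$, let $E^s(x)$ be the Oseledets line with exponent $-\chi(x)$.
\begin{itemize}
\item[(P1)] Up to a null set, $\{\chi>0\}$ is a finite or countable union of invariant sets of positive measure, on each of which the system is ergodic. We call them components.
\item[(P2)] Let $W^s(x)=\{z:\limsup_{t\to\infty}t^{-1}\log\dist(S^tx,S^tz)<0\}$. For almost every $x$ with $\chi(x)>0$, this set is an injectively immersed $C^2$ copy of $\R$, tangent to $E^s(x)$ at $x$ and depending measurably on $x$.
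\item[(P3)] Let $\Gamma'$ be a subset of full measure of a component $\Gamma$. For almost every $x\in\Gamma$, almost every point of $W^s(x)$ with respect to arc length belongs to $\Gamma'$.
\end{itemize}
By definition, the sets $W^s(x)$ are permuted by the dynamics, and any two of them coincide or are disjoint.

\begin{proof}[Proof of Lemma~\ref{lem:3d}]
It remains to verify (I). If $\chi(x)=0$, then $F(x)=\{0\}$. So fix a component $\Gamma$, on which $F(x)=\R b(x)\oplus E^s(x)$. Let $\cK$ be the support of $m|_\Gamma$. This is a compact invariant set, and the forward orbit of almost every $x\in\Gamma$ is dense in it. We therefore need only consider subspaces $V$ invariant under $Db(y)$ for all $y\in\cK$.

Such a subspace satisfies $B_t(y)V=V$ for $y\in\cK$ and $t\in\R$. The Oseledets theorem for the restriction to $V$ shows that, at almost every $y\in\Gamma$, it is a sum of some of the three Oseledets lines. By ergodicity, the exponents of the lines that occur do not depend on $y$. In particular, there are at most eight such subspaces. If (I) fails on a subset of $\Gamma$ of positive measure, then one of them satisfies
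\[
\{0\}\ne V\subset F(y)\qquad\text{for almost every }y\in\Gamma.
\]
There are two cases.

\emph{Case 1: $b(y)\in V$ almost everywhere on $\Gamma$.} Let $\Pi$ be the orthogonal projection onto $V^\perp$. Since $\Pi b=0$ almost everywhere on $\Gamma$, its derivative $\Pi Db$ vanishes almost everywhere on $\Gamma$, and hence on $\cK$. Thus $\Pi B_n(y)=\Pi$ for $y\in\cK$. For almost every $y\in\Gamma$ and $0\ne u\in E(y)$, we get $B_n(y)u-u\in V\subset F(S^ny)$, and therefore
\[
B_n(y)u=P(S^ny)B_n(y)u=P(S^ny)u.
\]
The left-hand side grows exponentially, while the right-hand side is bounded along a subsequence by recurrence. This is a contradiction.

\emph{Case 2: $V=E^s(y)$ almost everywhere on $\Gamma$.} Let $e$ be a unit vector in $V$. By (P2) and (P3), there is a stable manifold such that almost all of its points $z$ belong to $\cK$, have tangent line $V$, and satisfy $t^{-1}\log|B_{-t}(z)e|\to\chi(z)>0$. This curve is straight.

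Take a compact segment $\Sigma$ in it and lift both $\Sigma$ and the flow to $\R^3$. Since $B_{-t}(z)V=V$, the embedded arc $S^{-t}\Sigma$ is again a straight segment. Its length is the distance between its endpoints, so
\[
\int_\Sigma|B_{-t}(z)e|\,dz\le|\Sigma|+2t\|b\|_\infty.
\]
After division by $t$, the integrand tends to infinity almost everywhere. This contradicts Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:2d}]
If $H$ meets every component in a set of positive measure, then (I$'$) holds by ergodicity. So there is a component $\Gamma$ on which $\ell_x=0$ almost everywhere. By \eqref{eq:ell}, $D^2f(x)(e(x),e(x))$ is then tangent to $W^s(f(x))$ at $f(x)$.

Let $\kappa(x)\geq0$ be the curvature of $W^s(x)$ at $x$, and let $j(x)=|Df(x)e(x)|$. If $g$ parametrizes $W^s(x)$ by arc length with $g(0)=x$, then
\[
(f\circ g)''(0)=Df(x)g''(0)+D^2f(x)(e(x),e(x)).
\]
The last term is tangential. Since $|\det Df|=1$, the normal component of the first term has length $\kappa(x)/j(x)$. Dividing by the squared speed, we get $\kappa(f(x))=\kappa(x)j(x)^{-3}$. Hence
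\[
\kappa(f^n(x))=\kappa(x)\,|Df^n(x)e(x)|^{-3},
\]
which tends to infinity unless $\kappa(x)=0$. By recurrence, $\kappa=0$ almost everywhere on $\Gamma$. By (P2) and (P3), $W^s(x)$ is straight for almost every $x\in\Gamma$.

The length of $W^s(f^{-n}(x))$ equals $\int_{W^s(x)}|Df^{-n}(z)e(z)|\,dz$. By (P3) and Fatou's lemma, it tends to infinity. Using recurrence once more, we conclude that $W^s(x)$ has infinite length for almost every $x\in\Gamma$. Being straight and injectively immersed, it contains a half-line of irrational slope. Such a half-line is dense in $\T^2$ and meets every segment not parallel to it.

Fix a typical $x\in\Gamma$ and write $e=e(x)$. The straight curves $W^s(x)$ and $W^s(f(x))$ coincide or are disjoint, so they are parallel. Thus $Df(z)e\in\R e$ for all $z\in W^s(x)$, and by density for all $z\in\T^2$.

Let $\nu$ be a unit normal to $e$ and let $\tilde f$ be a lift of $f$. The function $\nu\cdot\tilde f$ is constant on lines parallel to $e$. So is its derivative in the direction $\nu$, which is the diagonal entry $\nu\cdot Df(z)\nu$. This entry is a continuous function on $\T^2$, and the lines are dense in $\T^2$, so it is constant. The determinant of $Df$ is constant as well. Hence, in the basis $(e,\nu)$, all the matrices $Df(z)$ are upper triangular with the same diagonal.
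\end{proof}

\end{document}
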